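\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tn}[1]{[\![#1]\!]}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
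\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title[Boundary Harnack principle for Volterra processes]{The Dirichlet problem and a boundary Harnack principle for stochastic Volterra processes with singular kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60H20, 60G22, 35R15, 35K20, 60J45}
\keywords{Stochastic Volterra equations, Kolmogorov equations, exit times, boundary Harnack principle, persistence exponent}

\begin{document}

\begin{abstract}
We develop a boundary theory for the backward Kolmogorov equation of an elliptic Stochastic Volterra Equation with multiplicative noise and power-law kernel, for every Hurst parameter $H\in(0,1/2)$. The equation lives on a Hilbert space of curves. We first show that the Cauchy--Dirichlet problem associated with any open subset of $\RR^d$ and any bounded Borel data has a unique bounded classical solution. Our main result is a boundary Harnack principle on the space of curves: near a $\Cc^2$ boundary, a solution with zero lateral data is the product of a universal Gaussian profile and a H\"older continuous function. It follows that the probability of survival from distance $\ep$ is asymptotic to a positive multiple of $\ep^{\theta/H}$, where $\theta\ge1/2$ is the persistence exponent of the Riemann--Liouville process. This exponent does not depend on the coefficients, the domain or the dimension, and Hopf's lemma fails throughout the rough regime.
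\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Exit problems for It\^o diffusions are boundary value problems, and the way solutions vanish at the boundary governs the probability of survival. We establish both facts for the Stochastic Volterra Equation (SVE)
\begin{equation}\label{eq:SVE}
X^y_t=y(t)+\int_0^tK(t-s)\,\D Z_s,\qquad \D Z_s=b(X^y_s)\,\D s+\sigma(X^y_s)\,\D W_s,\qquad K(t)=\frac{t^{H-1/2}}{\Gamma(H+1/2)}.
\end{equation}
Here $H\in(0,1/2)$, $W$ is an $m$-dimensional Brownian motion, $Z_0=0$ and $y:\RR^+\to\RR^d$ is an initial curve. First passage of processes with memory is a long-standing subject in statistical physics \cite{BMS13}, and it underlies the pricing of barrier contracts in rough models.

Let $S(t)y=y(t+\cdot)$. The curve lift
\begin{equation}\label{eq:lift}
\lambda^y(t)=S(t)y+\int_0^tS(t-s)K\,\D Z_s
\end{equation}
is a Markov process on a weighted Sobolev space $\Hh$, and $X^y_t=\lambda^y(t)(0)$. Gasteratos and Pannier \cite{GP25} proved that its backward Kolmogorov equation is well-posed on the whole space, for smooth terminal data, when $H>1/4$ or $\sigma$ is constant. We study this equation in the presence of a boundary.

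\subsection{Goals and obstacles}
Fix $T>0$, an open set $D\subset\RR^d$ and a bounded Borel function $\varphi$ on the parabolic boundary $\partial_pD=([0,T]\times\partial D)\cup(\{T\}\times D)$. With $\tau^y=\inf\{s\ge0:X^y_s\notin D\}$ and $\bar\tau=\tau^y\wedge(T-t)$, set
\begin{equation}\label{eq:u}
u(t,y)=\EE\big[\varphi(t+\bar\tau,X^y_{\bar\tau})\big],\qquad (t,y)\in\Oo:=\{(t,y)\in[0,T)\times\Hh:\ y(0)\in D\}.
\end{equation}
Three difficulties arise.
\begin{enumerate}\setlength\itemsep{4pt}
\item[\textbf{A)}] The generator differentiates twice along $K\notin\Hh$. The payoff in \eqref{eq:u} is a discontinuous function of the path, so the chain rule is unavailable. Moreover, the construction of the second tangent process along $K$ breaks down for $H\le1/4$.

$\Longrightarrow$ Obtain both derivatives from the noise.
\item[\textbf{B)}] Classical boundary estimates rest on barriers and on the interior Harnack inequality. We have neither, and the distance from $y(0)$ to $\partial D$ does not even determine the order of magnitude of $u(t,y)$; see Remark \ref{rem:profile}.

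$\Longrightarrow$ Identify the function of the curve that replaces this distance.
\item[\textbf{C)}] Near the boundary, survival is a rare event to which all time scales contribute. Girsanov's theorem does not remove a non-constant $\sigma$, and the time change and Lamperti transform used for diffusions are not available.

$\Longrightarrow$ Compare with a Gaussian process with small \emph{relative} error.
\end{enumerate}

\subsection{Contributions}
Throughout, $b,\sigma\in\Cc^3_b$ and $\sigma\sigma^\top$ is uniformly elliptic. Write $\sigma_i$ for the columns of $\sigma$, $\Dd$ for the derivative in $y$, and
\begin{align*}
\Tt v(t,y)&=\lim_{s\downarrow0}s^{-1}\big(v(t+s,S(s)y)-v(t,y)\big),\\
\Ll v(t,y)&=\Dd v(t,y)\big(Kb(y(0))\big)+\frac12\sum_{i=1}^m\Dd^2v(t,y)\big(K\sigma_i(y(0)),K\sigma_i(y(0))\big).
\end{align*}
At smooth curves $\Tt v=\partial_tv+\Dd v(y')$, so that $\Tt+\Ll$ is the operator of \cite{GP25}.

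\medskip
\textbf{A) The Cauchy--Dirichlet problem.} The derivatives of $u$ extend continuously to a Hilbert space $\Hh_*$ which contains $K$. This gives a meaning to $\Ll u$.
\begin{thmA}[See Theorem \ref{thm:Dirichlet}]
For every $H\in(0,1/2)$, every open $D$ and every bounded Borel $\varphi$, $u$ is the unique bounded classical solution of $\Tt u+\Ll u=0$ on $\Oo$ that attains $\varphi$ along the trajectories of the lift. For continuous $\varphi$, under an exterior cone condition, the boundary condition can be imposed pointwise.
\end{thmA}

\textbf{B) The boundary Harnack principle.} We call $y\in\Hh$ \emph{tempered} if
\begin{equation}\label{eq:tempered}
\tn y^2:=\sup_{n\ge1}\frac1n\int_{2^{-n}}^1|y'(x)|^2x^{1-2H}\,\D x<\infty .
\end{equation}
Almost surely, every state visited by the lift at a positive time is tempered (Proposition \ref{prop:tempered}). Let $R_t=\int_0^tK(t-s)\,\D B_s$ be the scalar Riemann--Liouville process. For a bounded connected $\Cc^2$ domain $D$, choose $\sd\in\Cc_b^2(\RR^d)$ that equals the signed distance near $\partial D$ and satisfies $D=\{\sd>0\}$. Put $\nu=|\sigma^\top\nabla\sd|$ and
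\begin{equation}\label{eq:Psi}
\Psi(y)=\PP\big(\sd(y(s))+\nu(y(0))R_s\ge0\text{ for all }s\in[0,1]\big).
\end{equation}
The following is our main result.
\begin{thmB}[See Theorem \ref{thm:BHP}]
Let $\varphi$ vanish on $[0,T]\times\partial D$ and let $t<T$. On bounded sets of tempered curves starting near $\partial D$, the quotient $u(t,\cdot)/\Psi$ is bounded and H\"older continuous up to the boundary. It is bounded away from zero if $\varphi\ge0$ and $\varphi(T,\cdot)$ is bounded away from zero on some ball.
\end{thmB}
Thus the whole boundary layer of the nonlinear, multidimensional equation is that of a scalar Gaussian process.

\medskip
\textbf{C) The universal exponent.} The persistence exponent $\theta=\theta(H)$ is defined by $\PP(R\ge-1\text{ on }[0,t])=t^{-\theta+o(1)}$ as $t\to\infty$. We identify points with constant curves.
\begin{thmC}[See Corollary \ref{cor:exponent}]
There are $\kappa>0$ and a positive H\"older continuous function $c_T$ on $\partial D$ such that
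\[
\PP(\tau^x>T)=\sd(x)^{\theta/H}\big(c_T(z)+O(\sd(x)^\kappa)\big)\qquad\text{as }x\to\partial D,
\]
where $z$ is the point of $\partial D$ nearest to $x$. Moreover $\theta/H\ge1/(2H)>1$.
\end{thmC}
In particular the normal derivative of the survival probability is zero. For diffusions it is strictly positive, by Hopf's lemma.

\subsection{Relevant literature}
Kolmogorov equations for Volterra processes were introduced in path-dependent form by Viens and Zhang \cite{VZ19}. We use the framework of \cite{GP25}, which lists $H\le1/4$ and non-smooth data as open problems. Pannier \cite{Pan26} obtained integration by parts formulae of first and second order along Cameron--Martin directions, and Lemma \ref{lem:Girsanov} is a version of these. That paper reaches further directions for H\"older data, but leaves the direction $K$ open for multiplicative noise. For parabolic SPDEs, an obstruction analogous to $H>1/4$ was removed by Br\'ehier and Debussche \cite{BD18}. Like them we exploit a cancellation under the expectation, though we use no Malliavin calculus. Our localisation trades an approximation error against the growth of derivatives, in the spirit of \cite{FP10}.

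Theorem B is modelled on the boundary estimates of Krylov \cite{Kry83} and Fabes, Safonov and Yuan \cite{FSY99}. In Hilbert spaces, Dirichlet problems have been studied for Ornstein--Uhlenbeck operators; see \cite{DL10} and its references. We know of no earlier boundary Harnack principle for Volterra processes.

The closest work on first passage is Gaussian. Molchan \cite{Mol99} found the persistence exponent of fractional Brownian motion. Sharp asymptotics for that process were obtained by M\"onch \cite{Mon26} in the rough case; see also \cite{SP26}. M\"onch also uses convex conditioning and sign properties of the precision matrix. The exponent $\theta$ is studied in \cite{AD13,AK20}, and Cameron--Martin shifts are used in \cite{AD13} to move the barrier. The link between Green functions and the sign of precision matrices is classical \cite{Eis03}. What we need from the Gaussian theory is a set of estimates that hold uniformly over all tempered barriers, and we prove these in Section \ref{sec:Gauss}.

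\subsection{Perspectives}
Our arguments use uniform ellipticity and the power-law kernel. Hence Theorem A with $D=\RR^d$ complements \cite{GP25} without containing it, since that paper allows degenerate noise, general kernels and data depending on the whole terminal curve. We do not compute $\theta(H)$, which is known to diverge as $H\to0$ \cite{AK20}, nor the best H\"older exponent in Theorem B.

\subsection{Outline}
Section \ref{sec:notation} fixes the setting. Section \ref{sec:smoothing} proves a smoothing estimate for measurable payoffs, from which Section \ref{sec:Dirichlet} derives Theorem A. Section \ref{sec:Gauss} treats the Gaussian half-line problem, and Section \ref{sec:BHP} proves Theorems B and C. Two auxiliary proofs are in the appendix.

\section{Notation, function spaces and assumptions}\label{sec:notation}

\begin{assumption}
$H\in(0,1/2)$, $b\in\Cc^3_b(\RR^d;\RR^d)$, $\sigma\in\Cc_b^3(\RR^d;\RR^{d\times m})$ and $\sigma\sigma^\top\ge c_0I$ for some $c_0>0$.
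\end{assumption}
The filtration $(\Ff_t)$ is the augmented filtration of $W$, and $\star$ denotes convolution on $\RR^+$. We set
\[
\alpha=H+\tfrac12,\qquad \eta=H/10,\qquad \widetilde K(t)=t^{-\alpha}/\Gamma(1-\alpha),\qquad\text{so that}\quad K\star\widetilde K=1.
\]
The H\"older seminorm of exponent $1/2-\eta$ on an interval $I$ is $[\,\cdot\,]_I$, and $\|\cdot\|_q$ is the norm of $L^q(\Omega)$. Constants in $\lesssim$ may depend on $H,b,\sigma,T$ and on fixed exponents. A bound written with $\lesssim_q$ holds for every $q\ge1$, with a constant depending on $q$. The letter $N\ge1$ denotes a finite exponent that may increase from line to line.

\subsection{A scale of weighted Sobolev spaces}
For $-H/2\le a<1/2$, let $E_a$ be the Hilbert space of locally absolutely continuous $h:(0,\infty)\to\RR^d$ with
\[
|h|_a^2=\int_0^\infty\big(|h|^2+|h'|^2\big)w_a\,\D x<\infty,\qquad w_a(x)=\Big(\frac x{1+x}\Big)^{1+2a}e^{-x}.
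\]
We use the same notation for the norm of a linear or bilinear form with respect to $|\cdot|_a$. The state space is $\Hh=E_{-H/2}$. The space of directions is $\Hh_*=E_{a_*}$ with $a_*=(1-H)/2$. We let $\Hh^0$ consist of the elements of $\Hh$ that vanish near $0$, and write $\|h'\|=\|h'\|_{L^2(0,T)}$. Fix a smooth $\chi:\RR^+\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi_\rho=\chi(\cdot/\rho)$.

\begin{lemma}\label{lem:spaces}
Let $0<\rho\le1$ and $0<x\le T\vee2$.
\begin{enumerate}
\item $|h|_a$ is non-increasing in $a$, $S$ is strongly continuous on $E_a$, and $|S(\rho)h|_\Hh\lesssim\rho^{-1}|h|_a$.
\item $|h(x)|+x^{-H/2}|h(x)-h(0)|\lesssim|h|_\Hh$, and $|h(x)|\lesssim x^{-a}|h|_a$ for $a>0$.
\item For $0<a\le a'$ and $g=(1-\chi_\rho)h$, we have $|\chi_\rho h|_{a'}\lesssim\rho^{a'-a}|h|_a$ and $|g|_\Hh+\|g'\|\lesssim\rho^{-1}|h|_a$. The space $\Hh^0$ is dense in $E_a$ for $a>0$.
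\item $|S(x)K|_a+x|S(x)K'|_a\lesssim x^{a+H-1/2}$ for $a<1/2-H$, while $K\RR^d\subset\Hh_*$.
\end{enumerate}
\end{lemma}
The proof is in Appendix \ref{app:spaces}.

\subsection{Properties of the lift}
The weight $w_{-H/2}$ is admissible in the sense of \cite{GP25}. By \cite[Section 3]{GP25}, for $y\in\Hh$ the system \eqref{eq:SVE}--\eqref{eq:lift} has a unique strong solution, and $\lambda^y$ is a time-homogeneous Markov process with continuous paths in $\Hh$. Suppose $\tilde\lambda^{\tilde y}$ is driven by $OW$, with $O$ an orthogonal matrix. The BDG and Volterra--Gr\"onwall inequalities give the usual stability bound
\begin{equation}\label{eq:stab}
\sup_{t\le T}\big\||\lambda^y(t)-\tilde\lambda^{\tilde y}(t)|_\Hh\big\|_q\lesssim_q|y-\tilde y|_\Hh+|O-I|.
\end{equation}

Let $Y$ be an It\^o process with bounded coefficients and $Y_0=0$. Suppose its drift and diffusion coefficients are bounded by $c_1$ and $c_2$ on $[s,s+\ell]$. Kolmogorov's criterion gives
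\begin{equation}\label{eq:Kolm}
\EE\big[[Y]_{[s,s+\ell]}^q\,\big|\,\Ff_s\big]^{1/q}\lesssim_q c_1\ell^{1/2+\eta}+c_2\ell^\eta .
\end{equation}
Integration by parts gives $\int_0^tK(t-s)\D Y_s=K(t)Y_t+\int_0^tK'(t-s)(Y_s-Y_t)\D s$, and the same identity for the shifted kernel. With Lemma \ref{lem:spaces}(4) we obtain, almost surely for all $t\le T$,
\begin{equation}\label{eq:path}
\Big|\int_0^tK(t-s)\D Y_s\Big|\lesssim t^{H-\eta}[Y]_{[0,t]},\qquad\Big|\int_0^tS(t-s)K\,\D Y_s\Big|_\Hh\lesssim t^{4\eta}[Y]_{[0,t]}.
\end{equation}

\begin{lemma}\label{lem:Girsanov}
Let $G$ be a bounded Borel function on $\Cc([0,T];\RR^d)$ and $U(y)=\EE[G(X^y)]$. For $h\in\Hh^0$ set $I^h=\int_0^T\big(\sigma^\top(\sigma\sigma^\top)^{-1}(X^y_s)(\widetilde K\star h')(s)\big)\cdot\D W_s$. Then $\langle I^h\rangle\lesssim\|h'\|^2$ and
\begin{equation}\label{eq:Girs}
U(y+h)=\EE\big[G(X^y)\exp\big(I^h-\tfrac12\langle I^h\rangle\big)\big].
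\end{equation}
Consequently $U$ is smooth along $\Hh^0$, with
\begin{equation}\label{eq:forms}
\Dd U(y)(h)=\EE[G(X^y)I^h],\qquad\Dd^2U(y)(h,k)=\EE\big[G(X^y)(I^hI^k-\langle I^h,I^k\rangle)\big],
\end{equation}
and $|\Dd^jU(y)(h_1,\dots,h_j)|\lesssim\|G(X^y)\|_2\prod_i\|h_i'\|$ for $j\le3$.
\end{lemma}
\begin{proof}
We have $h=K\star(\widetilde K\star h')$, and $\|\widetilde K\star h'\|_{L^2(0,T)}\lesssim\|h'\|$ by Young's inequality. Under the measure with density $\exp(I^h-\frac12\langle I^h\rangle)$, the process $X^y$ therefore solves \eqref{eq:SVE} with initial curve $y+h$. Uniqueness in law gives \eqref{eq:Girs}. The rest follows by differentiation and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Tempered curves}
For a continuous function $f$ and $j\ge0$, put $m_j(f)=2^{jH}\sup_{x\le2^{-j}}|f(x)-f(0)|$. Let $e_k^2$ be the integral of $|y'|^2x^{1-2H}$ over $[2^{-k-1},2^{-k}]$. The Cauchy--Schwarz inequality gives $m_j(y)\lesssim\sum_{i\ge0}2^{-iH}e_{j+i}$, and hence
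\begin{equation}\label{eq:mj}
\sum_{j<n}m_j(y)^2\lesssim\sum_{i\ge0}2^{-iH}\sum_{j<n}e_{j+i}^2\lesssim n\tn y^2 .
\end{equation}

\begin{proposition}\label{prop:tempered}
Let $y\in\Hh$. Almost surely, $\lambda^y(t)$ is tempered for all $t\in(0,T]$.
\end{proposition}
\begin{proof}
The contributions of $S(t)y$ and of the drift to $\partial_x\lambda^y(t)$ lie in $L^2((0,1),x^{1-2H}\D x)$. It remains to consider $\xi_t(x)=\int_0^tK'(t-s+x)\D Y_s$, where $\D Y=\sigma(X^y)\D W$.

Let $F_n=L^2([2^{-n},1],x^{1-2H}\D x)$, and define $\Gamma_n:L^2(\RR^+)\to F_n$ by $\Gamma_ng(x)=\int_0^\infty K'(s+x)g(s)\D s$. Since $x^{1/2-H}|K'(s+x)|\lesssim(s+x)^{-1}$, Hilbert's inequality gives $\|\Gamma_n\|\lesssim1$, and integration gives $\operatorname{Tr}\Gamma_n\Gamma_n^*\lesssim n$. As $\sigma$ is bounded,
\[
\EE\exp\langle e,\xi_t\rangle_{F_n}\le\exp(C|\Gamma_n^*e|^2),\qquad e\in F_n .
\]
Average this over a centred Gaussian $e$ with covariance $2cI$ in a finite-dimensional subspace, and let the subspace increase to $F_n$. For small $c>0$ we get
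\[
\EE\exp\big(c|\xi_t|_{F_n}^2\big)\le\det(I-4cC\,\Gamma_n\Gamma_n^*)^{-1/2}\le e^{C'n}.
\]
By Borel--Cantelli there is a constant $L$ such that, almost surely for large $n$, $|\xi_t|_{F_n}^2\le Ln$ at all multiples $t\le T$ of $2^{-5n}$. Extending $Y$ by zero to negative times, we have $\xi_t(x)=K'(x)Y_t+\int_0^\infty K''(s+x)Y_{t-s}\D s$. Thus $|\xi_t(x)-\xi_{t'}(x)|\lesssim x^{-3/2}|t-t'|^{1/2-\eta}[Y]_{[0,T]}$. This is bounded for $x\ge2^{-n}$ and $|t-t'|\le2^{-5n}$, which covers all other times.
\end{proof}

\section{Smoothing in singular directions}\label{sec:smoothing}

We show that a payoff which ignores the start of the path has an expectation that is twice differentiable along very singular directions.

\begin{proposition}\label{prop:smoothing}
Let $0<a<1/2$ and $0<s\le1\wedge T$. Let $G:\Cc([s,T];\RR^d)\to[-1,1]$ be Borel and $U(y)=\EE[G(X^y)]$. The forms \eqref{eq:forms} extend to $E_a$ and satisfy, uniformly in $G$, $s$ and $y\in\Hh$,
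\begin{equation}\label{eq:smoothing}
|\Dd U(y)|_a+|\Dd^2U(y)|_a\lesssim s^{-N}.
\end{equation}
Moreover, for all $y,h,k\in\Hh$,
\begin{equation}\label{eq:Taylor}
\begin{aligned}
U(y+h)-U(y)&=\int_0^1\Dd U(y+\ep h)(h)\,\D\ep,\\
\Dd U(y+h)(k)-\Dd U(y)(k)&=\int_0^1\Dd^2U(y+\ep h)(h,k)\,\D\ep.
\end{aligned}
\end{equation}
\end{proposition}

\subsection{Tangent processes}
We only use tangent processes along $h,k\in\Hh$. These directions are bounded on $[0,T]$, so the solution is twice continuously differentiable along them in every $L^q(\Omega)$, for every $H$. Write $\D\mathbf W=(\D t,\D W)$ and $\Sigma=(b,\sigma)$. The derivatives of $X=X^y$ solve
\[
\xi^h=h+K\star\big(\Sigma'(X)\xi^h\,\D\mathbf W\big),\qquad
\xi^{hk}=K\star\big((\Sigma'(X)\xi^{hk}+\Sigma''(X)(\xi^h,\xi^k))\,\D\mathbf W\big).
\]
Let $Jf=f+t^{2H-1}\star f$. On $[0,T]$ the resolvent of a multiple of $t^{2H-1}$ is $O(t^{2H-1})$. The BDG, Minkowski and Volterra--Gr\"onwall inequalities therefore give
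\begin{equation}\label{eq:xi}
\|\xi^h\|_4^2\lesssim J|h|^2,\qquad\|\xi^{hk}\|_2^2\lesssim J\big(J|h|^2\cdot J|k|^2\big).
\end{equation}
The derivatives of $\lambda^y(\ell)$ are $\zeta^h=S(\ell)h+V^h$ and $\zeta^{hk}$. Here $V^h$ and $\zeta^{hk}$ are the integrals of $S(\ell-\cdot)K$ over $[0,\ell]$ against the two differentials above. Note that $t^p\star Jf\lesssim t^p\star f$ for $p>-1$ and $f\ge0$. Hence Lemma \ref{lem:spaces}(4) yields, for $0<a<1/2-H$,
\begin{equation}\label{eq:zeta}
\begin{aligned}
\EE|V^h|_a^2&\lesssim\int_0^\ell(\ell-v)^{2a+2H-1}|h(v)|^2\D v,\qquad \EE|\lambda^y(\ell)-S(\ell)y|_a^2\lesssim\ell^{2a+2H},\\
\EE|\zeta^{hk}|_a^2+\ell^{-1}|\EE\zeta^{hk}|_a^2&\lesssim\int_0^\ell(\ell-v)^{2a+2H-1}\big(J|h|^2\cdot J|k|^2\big)(v)\,\D v .
\end{aligned}
\end{equation}
The mean gains a factor $\ell$ because only the drift contributes to it.

\subsection{Proof of Proposition \ref{prop:smoothing}}
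Assume until Step 3 that $G$ is a $\Cc_b^\infty$ function of finitely many values of the path. For $t\le s/2$ let $U_t(y)=\EE[G(X^y_{\cdot-t})]$, so that $U_t\in\Cc_b^2(\Hh)$ and $U_0=U$. The Markov property gives $U_t(y)=\EE[U_{t+\ell}(\lambda^y(\ell))]$. Hence
\begin{equation}\label{eq:chain}
\begin{aligned}
\Dd U_t(y)(h)&=\EE\big[\Dd U_{t+\ell}(\lambda^y(\ell))(\zeta^h)\big],\\
\Dd^2U_t(y)(h,k)&=\EE\big[\Dd^2U_{t+\ell}(\lambda^y(\ell))(\zeta^h,\zeta^k)+\Dd U_{t+\ell}(\lambda^y(\ell))(\zeta^{hk})\big].
\end{aligned}
\end{equation}
Put $\mm_a(t)=\sup_y(|\Dd U_t(y)|_a+|\Dd^2U_t(y)|_a)$, where the directions range over $\Hh$. We say that $(P_a)$ holds if $\mm_a(t)\le Cs^{-N}$ for $t\le cs$, with constants $c\in(0,1/2]$, $C$, $N$ that do not depend on $G$ or $s$.

\smallskip
\noindent\underline{\textbf{Step 1:} $(P_a)$ for small $a$.}
Let $0<a<\min(1/4,1/2-H)$ and $|h|_a,|k|_a\le1$. Then $J|h|^2$ and $J|k|^2$ are $O(v^{-2a})$, and $v^{-4a}$ is integrable. By \eqref{eq:xi}, $\sup_{t\le s/2}\mm_a(t)$ is finite, with a bound that depends on $G$ for now.

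By \eqref{eq:zeta} and Lemma \ref{lem:spaces}(1), each of $\zeta^h,\zeta^k,\zeta^{hk}$ has norm $O(\ell^{-1})$ in $L^2(\Omega;E_{a/2})$. In \eqref{eq:chain}, split each of them as $\chi_\rho\zeta+(1-\chi_\rho)\zeta$. By Lemma \ref{lem:spaces}(3), a term containing some $\chi_\rho\zeta$ gains a factor $\rho^{a/2}$. The remaining terms are bounded by Lemma \ref{lem:Girsanov}. So for $\rho\le1$ and $t+\ell\le s/2$,
\[
\mm_a(t)\le C\ell^{-2}\big(\rho^{a/2}\,\mm_a(t+\ell)+\rho^{-2}\big).
\]
Take $N=2+8/a$ and choose $\rho$ so that $C\ell^{-2}\rho^{a/2}=2^{-N-1}$. Then $\mm_a(t)\le2^{-N-1}\mm_a(t+\ell)+C'\ell^{-N}$. Iterate from $t\le s/4$ with the steps $\ell_n=2^{-n-2}s$, $n\ge1$. The remainder tends to zero because $\mm_a$ is bounded, and we obtain $\mm_a(t)\lesssim s^{-N}$.

\smallskip
\noindent\underline{\textbf{Step 2:} If $0<a<1/2-H$ and $a<a'<a+H$, then $(P_a)$ implies $(P_{a'})$.}
Let $t,\ell\le cs/2$ and $4r\le\ell$. Suppose that $h$ is supported in $[0,2r]$, and that $|h|,|k|\le1$ on $[0,\ell]$. Then $S(\ell)h=0$. Since $2a+2H-1<0$, \eqref{eq:zeta} gives
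\[
\EE|\zeta^h|_a^2+\EE|\zeta^{hk}|_a^2+\ell^{-1}|\EE\zeta^{hk}|_a^2\lesssim r^{2a+2H},\qquad\EE|V^k|_a^2\lesssim\ell^{2a+2H}.
\]
Write the last term of \eqref{eq:chain} as
\[
\Dd U_{t+\ell}(S(\ell)y)(\EE\zeta^{hk})+\EE\Big[\big(\Dd U_{t+\ell}(\lambda^y(\ell))-\Dd U_{t+\ell}(S(\ell)y)\big)(\zeta^{hk})\Big].
\]
By $(P_a)$, these two terms are $O(s^{-N}r^{a+H}\ell^{1/2})$ and $O(s^{-N}r^{a+H}\ell^{a+H})$. As $\ell^{1/2}\le\ell^{a+H}$, we find
\begin{equation}\label{eq:atom}
|\Dd U_t(y)(h)|\lesssim s^{-N}r^{a+H},\qquad|\Dd^2U_t(y)(h,k)|\lesssim s^{-N}r^{a+H}\big(\ell^{a+H}+|S(\ell)k|_a\big).
\end{equation}

Now take any $h,k\in\Hh$ with $|h|_{a'},|k|_{a'}\le1$. With $r_j=2^{-j}cs/8$, write
\[
h=\bar h+\sum_{j\ge0}h_j,\qquad\bar h=(1-\chi_{r_0})h,\qquad h_j=(\chi_{r_j}-\chi_{r_{j+1}})h,
\]
and likewise for $k$. By Lemma \ref{lem:spaces} the series converges in $E_a$, and $\sup|h_j|\lesssim r_j^{-a'}$. Moreover $\sup_{[0,T]}|\bar k|+|\bar k|_a+\|\bar k'\|\lesssim s^{-1}$. Apply \eqref{eq:atom} with $\ell=4(r_i\vee r_j)$ to the pair $(h_i,k_j)$, and with $\ell=4r_i$ to the pair $(h_i,\bar k)$. This gives
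\[
|\Dd^2U_t(h_i,k_j)|\lesssim s^{-N}(r_ir_j)^{a+H-a'},\qquad|\Dd U_t(h_i)|+|\Dd^2U_t(h_i,\bar k)|\lesssim s^{-N}r_i^{a+H-a'}.
\]
These bounds are summable, and the pairs $(\bar h,k_j)$ are handled by symmetry. The terms involving only $\bar h$ and $\bar k$ are $O(s^{-2})$ by Lemma \ref{lem:Girsanov}. This proves $(P_{a'})$. Finitely many iterations give $(P_a)$ for every $a\in(0,1/2)$.

\smallskip
\noindent\underline{\textbf{Step 3:} Borel payoffs.}
Suppose that $G_n\to G$ pointwise, $|G_n|\le1$, and that each $G_n$ satisfies the conclusion with the constants just found. Then $U_n\to U$ pointwise, and the forms \eqref{eq:forms} converge on $\Hh^0$ at every $y$. By \eqref{eq:smoothing} and density they converge on $E_a$, and \eqref{eq:Taylor} passes to the limit by dominated convergence. So the payoffs satisfying the conclusion form a class closed under pointwise limits. It contains the smooth cylindrical functions with values in $[-1,1]$, hence all Borel functions with values in $[-1,1]$.\qed

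\section{The Cauchy--Dirichlet problem}\label{sec:Dirichlet}

Functions on $\Oo$ are extended by zero outside $\Oo$.

\begin{definition}\label{def:class}
A continuous function $v:\Oo\to\RR$ is a \emph{classical solution} if the following hold.
\begin{enumerate}
\item[i)] $v$ is twice Gateaux differentiable in $y$. The derivatives extend to bounded forms on $\Hh_*$ with locally bounded norms. For fixed directions in $\Hh_*$, they are continuous in $(t,y)$.
\item[ii)] $\Tt v$ exists and $\Tt v+\Ll v=0$ at every point of $\Oo$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:class}
Condition i) makes $\Ll v$ continuous, so $\Tt v$ is continuous too. Since $S(\delta)K\to K$ in $\Hh_*$, the derivatives along $K$ are the singular derivatives of \cite{GP25}. If $y'\in\Hh_*$, then $(S(s)y-y)/s\to y'$ in $\Hh_*$, and so $\Tt v=\partial_t^+v+\Dd v(y')$.
\end{remark}

We call $(t_0,y_0)$ a \emph{tempered boundary point} if $y_0$ is tempered and $(t_0,y_0(0))\in\partial_pD$. Set
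\[
\Lambda(t,y)=1+|y|_\Hh+\dist(y(0),D^c)^{-1}+(T-t)^{-1}.
\]

\begin{theorem}\label{thm:Dirichlet}
Let $D$ be open and $\varphi:\partial_pD\to[-1,1]$ be Borel.
\begin{enumerate}
\item (Existence) The function \eqref{eq:u} is a classical solution, and $|\Dd u|_{a_*}+|\Dd^2u|_{a_*}\lesssim\Lambda^N$.
\item (Uniqueness) It is the only bounded classical solution $v$ such that, for every $(t,y)\in\Oo$, $v(t+s,\lambda^y(s))\to\varphi(t+\bar\tau,X^y_{\bar\tau})$ almost surely as $s\uparrow\bar\tau$.
\item (Pointwise boundary condition) Suppose that $\varphi$ is continuous, and that each point of $\partial D$ is the vertex of a truncated open cone contained in $D^c$. Then $u$ is the only bounded classical solution that tends to $\varphi(t_0,y_0(0))$ at every tempered boundary point $(t_0,y_0)$.
\end{enumerate}
\end{theorem}

\begin{corollary}
For every open $D$ and $x\in D$, the law of $\tau^x$ has a continuous density on $(0,\infty)$.
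\end{corollary}
\begin{proof}
For $\varphi=1_{\{T\}\times D}$ we have $u(t,x)=\PP(\tau^x>T-t)$. Since $S(s)x=x$, this continuous function of $t$ has the continuous right derivative $-\Ll u(t,x)$. It is therefore $\Cc^1$, and $T$ is arbitrary.
\end{proof}

\subsection{The generator}
The next lemma takes the place of an It\^o formula.
\begin{lemma}\label{lem:generator}
Let $v$ be bounded and continuous on $\Oo$ and satisfy Definition \ref{def:class} i). As $\Delta\downarrow0$, uniformly on compact subsets of $\Oo$,
\[
\Delta^{-1}\Big(\EE\,v(t+\Delta,\lambda^y(\Delta))-v(t+\Delta,S(\Delta)y)\Big)\longrightarrow\Ll v(t,y).
\]
\end{lemma}
\begin{proof}
It suffices to take $(t_n,y_n)\to(t,y)\in\Oo$ and $\Delta_n\to0$. Let $V_n=\lambda^{y_n}(\Delta_n)-S(\Delta_n)y_n$. We know that $S(s)K\to K$ in $\Hh_*$, and that $\sup_{s\le\Delta_n}|X^{y_n}_s-y(0)|\to0$ in probability. Hence
\[
\Delta_n^{-1}\EE V_n\to Kb(y(0))\ \text{ in }\Hh_*,\qquad\Delta_n^{-1/2}\big(V_n-K\sigma(y(0))W_{\Delta_n}\big)\to0\ \text{ in }L^4(\Omega;\Hh_*).
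\]
By \eqref{eq:Kolm} and \eqref{eq:path}, $\PP(|V_n|_\Hh>\Delta_n^\eta)\lesssim_q\Delta_n^q$, so this event is negligible. On its complement, expand $v(t_n+\Delta_n,\cdot)$ at $S(\Delta_n)y_n$ with a second order integral remainder. The derivatives are evaluated at points that converge uniformly to $(t,y)$. They are thus uniformly bounded on $\Hh_*$, and they converge on the finite-dimensional space $K\RR^d$. The two limits above give the result.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Dirichlet}}
\noindent\textbf{(1)} By Lemma \ref{lem:spaces}(2) and \eqref{eq:path}, $\sup_{[0,s]}|X^y-y(0)|\lesssim s^{H/2}(|y|_\Hh+[Z]_{[0,s]})$. Fix $L>1$ and work on $\{\Lambda<L\}$. Markov's inequality gives $\PP(\tau^y\le s)\lesssim_q(L^2s^{H/2})^q$. So, with constants independent of $L$,
\begin{equation}\label{eq:early}
\PP(\tau^y\le s)\lesssim_qs^q\qquad\text{for }s\le s_0:=L^{-8/H}.
\end{equation}
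Let $s_j=2^{-j}s_0$ and extend $\varphi$ by zero. Define $U_j(y)$ as in \eqref{eq:u}, but with $\tau^y$ replaced by $\inf\{s\ge s_j:X^y_s\notin D\}$. Proposition \ref{prop:smoothing} applies to $U_j$ with $s=s_j$. The payoffs of $U_j$ and $u$ agree on $\{\tau^y>s_j\}$, so $U_j\to u(t,\cdot)$.

Let $F_j=U_{j+1}-U_j$ and $a\in(a_*,1/2)$. Split each direction with $\chi_\rho$. Use \eqref{eq:smoothing} for the terms that contain a part near the origin, and Lemma \ref{lem:Girsanov} with \eqref{eq:early} for the others. This gives
\[
|\Dd F_j|_{a_*}+|\Dd^2F_j|_{a_*}\lesssim_qs_j^{-N}\rho^{a-a_*}+s_j^q\rho^{-2}.
\]
Take $\rho$ to be a large power of $s_j$, and then $q$ large. The right side is then $O(s_j)$. Summing over $j$, we see that the forms \eqref{eq:forms} of $u(t,\cdot)$ extend to $\Hh_*$ with norms $O(L^N)$, and that \eqref{eq:Taylor} holds along segments in $\{\Lambda<L\}$. In particular $u$ is locally Lipschitz in $y$, locally uniformly in $t$.

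By the Markov property and \eqref{eq:early}, locally uniformly on $\Oo$,
\begin{equation}\label{eq:DPP}
\big|u(t,y)-\EE\,u(t+\Delta,\lambda^y(\Delta))\big|\le2\PP(\tau^y\le\Delta)=o(\Delta).
\end{equation}
Since $\lambda^y(\Delta)\to y$, it follows that $u$ is jointly continuous. For $h\in\Hh^0$, the third derivative of $\ep\mapsto u(t,y+\ep h)$ is bounded uniformly on $\Oo$ by Lemma \ref{lem:Girsanov}. So $\Dd u(h)$ and $\Dd^2u(h,h)$ are uniform limits of difference quotients, and hence continuous. Polarisation and density extend this to all directions in $\Hh_*$. With \eqref{eq:Taylor}, we obtain condition i). Condition ii) follows from \eqref{eq:DPP} and Lemma \ref{lem:generator}.

\smallskip
\noindent\textbf{(2)} For $s<\bar\tau$, $u(t+s,\lambda^y(s))$ equals the continuous martingale $\EE[\varphi(t+\bar\tau,X^y_{\bar\tau})|\Ff_s]$. So $u$ has the stated limit.

Let $v$ be a bounded classical solution. Since $\Tt v$ is continuous, $v(t+\Delta,S(\Delta)y)-v(t,y)=\int_0^\Delta\Tt v(t+s,S(s)y)\D s$ for small $\Delta$. Lemma \ref{lem:generator} then gives $\EE\,v(t+\Delta,\lambda^y(\Delta))-v(t,y)=o(\Delta)$, uniformly on any compact $\mathcal K\subset\Oo$. For $(t,y)\in\mathcal K$ let $\varsigma=\inf\{s:(t+s,\lambda^y(s))\notin\mathcal K\}$. Sum the increments of $v$ over the steps $[i\Delta,(i+1)\Delta]$ with $i\Delta\le\varsigma$, and let $\Delta\to0$. This gives
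\[
v(t,y)=\EE\,v(t+\varsigma,\lambda^y(\varsigma)).
\]
By tightness there are compact sets $C_n\subset\Hh$ that contain $\lambda^y([0,T])$ with probability at least $1-2^{-n}$. Take
\[
\mathcal K_n=[0,T-1/n]\times\{z\in C_n:\dist(z(0),D^c)\ge1/n\}.
\]
The corresponding times satisfy $\varsigma_n<\bar\tau$ and $\varsigma_n\to\bar\tau$ almost surely. The boundary condition and dominated convergence give $v=u$.

\smallskip
\noindent\textbf{(3)} By Proposition \ref{prop:tempered}, $(t+\bar\tau,\lambda^y(\bar\tau))$ is almost surely a tempered boundary point. So uniqueness follows from (2). To see that $u$ attains its data, it suffices to show that $\bar\tau\to0$ in probability as $(t,y)\to(t_0,y_0)$. This is clear if $t_0=T$.

Let $z=y_0(0)\in\partial D$. By \eqref{eq:mj} there are $s_n\downarrow0$ along which $s_n^{-H}(y_0(s_n)-z)$ converges. As $s\to0$, $s^{-H}(X^{y_0}_s-y_0(s))$ converges in law to a non-degenerate Gaussian vector. So $X_{s_n}^{y_0}$ lies in the exterior cone with probability bounded below for large $n$. By Fatou's lemma and Blumenthal's zero--one law, it does so infinitely often almost surely. The cone is open, and $X^y_{s_n}\to X^{y_0}_{s_n}$ in probability as $y\to y_0$, by \eqref{eq:stab}. Hence $\tau^y\to0$ in probability.\qed

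\section{The Gaussian half-line problem}\label{sec:Gauss}

For $f\in\Cc([0,1])$ with $f(0)>0$ and $0<r\le1$, define
\[
A_f(r)=\{f+R\ge0\text{ on }[0,r]\},\qquad p(f)=\PP(A_f(1)).
\]
These probabilities are positive, since $R$ has full support among continuous paths started at $0$. We call $f$ \emph{$L$-admissible} if $f(0)>0$ and $\sum_{j<n}m_j(f)^2\le Ln$ for all $n\ge1$. In this section constants and $N$ may depend on $L$, but never on $f(0)$.

\subsection{Monotonicity and log-concavity}
\begin{lemma}\label{lem:order}\
\begin{enumerate}
\item Closed increasing sets of paths are positively correlated under the law of $R$.
\item If $\Aa$ is a closed convex set of paths and $I$ is an interval, then $f\mapsto\PP(R\in\Aa,\ f+R\ge0\text{ on }I)$ is log-concave.
\item If $\rho\ge0$, $g\le f+\rho$ and $\Aa\subset\Cc([0,r])$ is closed and increasing, then
\[
\PP(R\in\Aa\,|\,A_f(r))\le\PP(R+\rho\in\Aa\,|\,A_g(r)).
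\]
\item For $t>r$, $R_t=\int_0^r\pi_t(s)R_s\D s+\int_r^tK(t-s)\D B_s$, where $\pi_t\ge0$ and $\int_0^r\pi_t\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Up to a constant, the covariance $\mathsf G(s,t)=\int_0^{s\wedge t}K(s-v)K(t-v)\D v$ is the Green function of the symmetric $2\alpha$-stable process killed on leaving $(0,\infty)$ \cite{Ray58}, \cite[Chapter VI]{Ber96}. Since $1<2\alpha<2$, this process has local times, and $\mathsf G(s,t)$ is proportional to the expected local time at $t$ starting from $s$. For a finite set $F$ and $t\in F$, the strong Markov property gives $\mathsf G(s,t)=\sum_{v\in F}h_v(s)\mathsf G(v,t)$, where $h_v(s)$ is the probability of first hitting $F$ at $v$. So the regression coefficients of $R_s$ on $(R_v)_{v\in F}$ are nonnegative, with sum at most one. Equivalently, the precision matrix $Q$ of $R$ at finitely many distinct positive times satisfies $Q_{ij}\le0$ for $i\ne j$, and $Q\mathbf 1\ge0$.

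On such a grid, the density proportional to $\exp(-\frac12x\cdot Qx)$ is therefore log-supermodular. The same is true of its normalised restriction $\mu$ to $\{x\ge-f\}$. By the FKG inequality \cite{KR80}, increasing functions are positively correlated under both. The law of $R+\rho$ given $R\ge-g$ on the grid has a density with respect to $\mu$ proportional to $\exp(\rho\,x\cdot Q\mathbf 1)1_{\{x\ge\rho-g\}}$. This density is increasing, so that law dominates $\mu$. Refining the grid proves the analogues of (1) and (3) for bounded continuous increasing functionals. The indicator of $\Aa$ is the decreasing limit of the functionals $(1-n\dist(\cdot,\Aa))_+$, which are of this type.

Claim (2) is the log-concavity of Gaussian measures \cite{Bor74}. For (4), take the classical prediction kernel
\[
\pi_t(s)=\frac{\sin\pi\alpha}\pi\Big(\frac{t-r}{r-s}\Big)^\alpha\frac1{t-s}.
\]
Beta integrals give $\int_{-\infty}^r\pi_t=1$ and $\int_v^r\pi_t(s)K(s-v)\D s=K(t-v)$. The stochastic Fubini theorem concludes the proof.
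\end{proof}

\subsection{Moving the barrier}
Set $\varpi(t)=t^{H+\eta}$ and $\varpi_\delta(t)=\varpi(t\wedge\delta)$. If $f$ is $L$-admissible, then $f\pm\varpi$ and $f-\varpi_\delta$ are $(2L+2)$-admissible.

\begin{lemma}\label{lem:moving}
Let $f$ be $L$-admissible, $0<r<1$ and $0<\delta\le\delta_0\le1$.
\begin{enumerate}
\item $\PP\big(f(t)+R_t\ge t^H\text{ on }[r,1]\big)\gtrsim r^N$, and $\PP(A_f(r))\lesssim r^{-N}p(f)$.
\item $p(f\pm t^{H+\kappa})\asymp p(f)$ for $\kappa\in\{\eta/2,\eta\}$.
\item $0\le p(f)-p(f-\varpi_\delta)\lesssim\delta^{\eta/2}p(f)$.
\item $\PP\big(A_{f+\varpi}(\delta_0)\setminus A_{f-\varpi}(\delta)\big)\lesssim\delta^{\eta/2}\delta_0^{-N}p(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A linear Cameron--Martin shift gives $\PP(R\ge x+1\text{ on }[\frac12,1])\ge e^{-C(1+x^2)}$ for $x\ge0$. The event in (1) holds as soon as $R\ge2^{-jH}(m_j(f)+1)$ on $[2^{-j-1},2^{-j}]$ for all $j<n:=\lceil\log_2(1/r)\rceil$. By scaling and Lemma \ref{lem:order}(1), this has probability at least $e^{-C(1+L)n}$. Using Lemma \ref{lem:order}(1) again gives $p(f)\gtrsim r^N\PP(A_f(r))$.

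(2) We first bound the conditional mean of $R$. For $s\in(0,1)$, let
\[
\rho=s^H+\sup_{[0,s]}|f-f(0)|\lesssim s^H\sqrt{\log(e/s)}.
\]
Then $f+\rho\ge s^H$ on $[0,s]$, so $\PP(A_{f+\rho}(s))\gtrsim1$ by scaling, and $p(f+\rho)\gtrsim s^N$ by (1). A centred Gaussian variable $\xi$ satisfies $\EE[\xi|A]\le\|\xi\|_2\sqrt{2\log(1/\PP(A))}$ for any event $A$. Hence Lemma \ref{lem:order}(3) gives
\begin{equation}\label{eq:mean}
\EE[R_s|A_f(1)]\le\rho+\EE[R_s|A_{f+\rho}(1)]\lesssim s^H\sqrt{\log(e/s)}.
\end{equation}
Let $\xi=C\int_0^1R_ss^{\kappa-H-1}\D s$. The covariance of $R$ is positive and homogeneous, so $\EE[R_t\xi]\ge t^{H+\kappa}$ on $[0,1]$ if $C$ is large. The Cameron--Martin formula, Jensen's inequality and \eqref{eq:mean} yield
\[
p(f-t^{H+\kappa})\ge\EE\big[e^{-\xi-\|\xi\|_2^2/2};A_f(1)\big]\ge p(f)\exp\big(-\EE[\xi|A_f(1)]-\tfrac12\|\xi\|_2^2\big)\gtrsim p(f).
\]
Log-concavity gives $p(f+t^{H+\kappa})\,p(f-t^{H+\kappa})\le p(f)^2$, and hence the upper bound.

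(3) We have $\varpi_\delta\le\ep\,t^{H+\eta/2}$ with $\ep=\delta^{\eta/2}$. By log-concavity and (2), $p(f-\varpi_\delta)\ge c^\ep p(f)$ for some $c>0$.

(4) Let $f_0=f+\varpi$, $f_1=f-t^{H+\eta/2}$ and $P_i=\PP(A_{f_i}(\delta_0))$. By (1) and (2), $p(f)\lesssim P_1\le P_0\lesssim\delta_0^{-N}p(f)$. We may therefore assume that $\ep:=2\delta^{\eta/2}\le1$. The function $(1-\ep)f_0+\ep f_1$ is at most $f_0$ everywhere, and at most $f-\varpi$ on $[0,\delta]$. By log-concavity, the probability in (4) is at most $P_0-P_0^{1-\ep}P_1^\ep\le\ep P_0\log(P_0/P_1)$.
\end{proof}

\subsection{Loss of memory}
Fix $0<r<1$, and let $\mathcal B^r$ be generated by the increments of $B$ after time $r$. For $r<\delta\le1$ set
\[
\Pi_f(\delta)=\frac{\PP(A_f(\delta)\,|\,\mathcal B^r)}{\PP(A_f(r))}\in[0,1].
\]
The next estimate holds even when $\PP(A_f(r))$ and $\PP(A_g(r))$ have very different orders of magnitude.

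\begin{lemma}\label{lem:memory}
If $f$ and $g$ are $L$-admissible, then $\EE\Pi_f(\delta)\gtrsim r^N$ and $\EE|\Pi_f(\delta)-\Pi_g(\delta)|\lesssim r^{-1}\|f-g\|_\infty$.
\end{lemma}
\begin{proof}
The first bound follows from Lemma \ref{lem:moving}(1). For the second, let $\rho=\|f-g\|_\infty$ and
\[
\Pi^x=\frac{\PP\big(A_g(r),\ g+x+R\ge0\text{ on }(r,\delta]\,\big|\,\mathcal B^r\big)}{\PP(A_g(r))},\qquad\psi(x)=\EE\Pi^x .
\]
Freeze the increments after $r$, which are independent of $R|_{[0,r]}$. By Lemma \ref{lem:order}(4), the condition $f+R\ge0$ on $(r,\delta]$ is then a closed increasing condition on $R|_{[0,r]}$. Raising $R|_{[0,r]}$ by $\rho$ raises the later values by at most $\rho$. So Lemma \ref{lem:order}(3) gives $\Pi_f(\delta)\le\Pi^{2\rho}$. Since $\Pi_g(\delta)=\Pi^0\le\Pi^{2\rho}$,
\[
\EE\big(\Pi_f(\delta)-\Pi_g(\delta)\big)_+\le\psi(2\rho)-\psi(0).
\]
The function $\psi$ is log-concave, non-decreasing and at most $1$. Lemmas \ref{lem:order}(1) and \ref{lem:moving}(1) give $\psi(-r^H)\gtrsim r^N$. Therefore
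\[
\psi(2\rho)-\psi(0)\le\log\frac{\psi(2\rho)}{\psi(0)}\le\frac{2\rho}{r^H}\log\frac1{\psi(-r^H)}\lesssim\frac\rho r .
\]
Exchanging $f$ and $g$ completes the proof.
\end{proof}

For constant barriers we get the counterpart for $R$ of the sharp asymptotics in \cite{Mon26,SP26}.
\begin{corollary}\label{cor:RL}
There is $c_H>0$ such that $p(\ep)=c_H\ep^{\theta/H}(1+O(\ep))$ as $\ep\downarrow0$. Moreover $\theta\ge1/2$.
\end{corollary}
\begin{proof}
By scaling, $\EE\Pi_\ep(1)=p(\ep)/p(\ep r^{-H})$. By Lemma \ref{lem:memory} this ratio has a limit in $(0,1]$ as $\ep\to0$, with error $O(\ep)$ uniformly in $r\in[1/2,1)$. The limit is multiplicative in $r$, so it equals $r^{\theta'}$ for some $\theta'\ge0$. Thus $F(\ep)=\log(\ep^{-\theta'/H}p(\ep))$ satisfies $|F(\ep)-F(\ep')|\lesssim\ep$ for $\ep\le\ep'\le2^H\ep$. Summing over scales, $F$ has a finite limit at $0$, with error $O(\ep)$. Scaling identifies $\theta'=\theta$.

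Since $B=\widetilde K\star R$, the event $A_\ep(1)$ implies that $B_t\ge-C\ep t^{1/2-H}$ on $[0,1]$. By Uchiyama's theorem on moving boundaries \cite{Uch80}, $\PP(B_t\ge-1-Ct^{1/2-H}\text{ on }[0,n])\lesssim n^{-1/2}$. Rescaling with $n=\ep^{-1/H}$ gives $p(\ep)\lesssim\ep^{1/(2H)}$.
\end{proof}

\section{The boundary Harnack principle}\label{sec:BHP}

Let $D$ be bounded and connected with $\Cc^2$ boundary, and let $\sd,\nu,\Psi$ be as in \eqref{eq:Psi}. Fix a collar $D_0=\{x\in D:\dist(x,\partial D)<\rho_0\}$ on which $\sd$ is the distance to $\partial D$. Then $\nu$ is Lipschitz and bounded below on $D_0$. Set
\[
\Yy_L=\{y\in\Hh:\ y(0)\in D_0,\ |y|_\Hh+\tn y\le L\}.
\]

\begin{theorem}[Boundary Harnack principle]\label{thm:BHP}
Let $L>0$ and $t\in[0,T)$. There are $C,\kappa>0$ such that the following holds for every Borel $\varphi:\partial_pD\to[-1,1]$ vanishing on $[0,T]\times\partial D$. For all $y,\tilde y\in\Yy_L$,
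\[
\Big|\frac{u(t,y)}{\Psi(y)}\Big|\le C,\qquad\Big|\frac{u(t,y)}{\Psi(y)}-\frac{u(t,\tilde y)}{\Psi(\tilde y)}\Big|\le C|y-\tilde y|_\Hh^\kappa .
\]
If also $\varphi\ge0$ and $\varphi(T,\cdot)$ is bounded away from zero on some ball in $D$, then $\inf_{\Yy_L}u(t,\cdot)/\Psi>0$. In that case $\tilde u(t,\cdot)/u(t,\cdot)$ is bounded and H\"older continuous on $\Yy_L$, for every function $\tilde u$ of the form \eqref{eq:u} with zero lateral data.
\end{theorem}

\begin{corollary}\label{cor:exponent}
For $t$ and $\varphi$ as above, there are $\kappa>0$ and a H\"older continuous function $c_\varphi$ on $\partial D$ such that
\[
u(t,x)=\sd(x)^{\theta/H}\big(c_\varphi(z)+O(\sd(x)^\kappa)\big)\qquad\text{as }x\to\partial D,
\]
where $z\in\partial D$ is nearest to $x$. Under the positivity assumption of Theorem \ref{thm:BHP}, $c_\varphi>0$. As $x\to z$, the law of $X^x_T$ given $\tau^x>T$ converges in total variation.
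\end{corollary}
\begin{proof}
Constant curves in $D_0$ belong to a fixed $\Yy_L$, and $\Psi(x)=p(\sd(x)/\nu(x))$. Combine Theorem \ref{thm:BHP} with Corollary \ref{cor:RL}. The last claim holds because $C$ and $\kappa$ do not depend on $\varphi$.
\end{proof}
The choice $\varphi=1_{\{T\}\times D}$ gives Theorem C.

\begin{remark}\label{rem:profile}
On the space of curves, $\Psi$ cannot be replaced by a function of $\sd(y(0))$. Indeed $s\mapsto\ep+cs^H$ is tempered. By Lemma \ref{lem:order}(1), applied on dyadic intervals, $p(\ep+cs^H)\gtrsim\PP(R\ge-c\text{ on }[\frac12,1])^{H^{-1}\log_2(1/\ep)}$. For large $c$ this is $\gtrsim\ep$, whereas $p(\ep)=o(\ep)$.
\end{remark}

By time-homogeneity we take $t=0$. From now on, constants may depend on $D$ and $L$.

\subsection{Gaussian approximation on the survival event}
For $y\in\Yy_L$, we drop the superscript $y$ and set
\[
f=\frac{\sd\circ y}{\nu(y(0))},\qquad e=\frac{\sigma^\top\nabla\sd}{\nu}(y(0)),\qquad B=e\cdot W .
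\]
We build $R$ from this Brownian motion $B$. Then $\Psi(y)=p(f)$. By \eqref{eq:mj}, $f$ is $L'$-admissible with $L'$ independent of $y$. A time is called \emph{dyadic} if it has the form $2^{-n}$.

\begin{lemma}\label{lem:good}
There is a dyadic $t_*\le T/2$, independent of $y\in\Yy_L$, with the following property. For dyadic $\delta\le t_*$ there are events $\Gg(\delta)\in\Ff_\delta$, decreasing in $\delta$, on which
\begin{equation}\label{eq:good}
\Big|\frac{\sd(X_s)}{\nu(y(0))}-f(s)-R_s\Big|\le\frac{\varpi(s)}2,\qquad|\lambda(s)-S(s)y|_\Hh\lesssim s^{4\eta}\qquad\text{for all }s\le\delta .
\end{equation}
These events satisfy
\begin{equation}\label{eq:bad}
\PP\Big(\big(\{\tau>\delta\}\cup A_{f+\varpi}(\delta)\big)\setminus\Gg(\delta)\Big)\lesssim_q\delta^q\,p(f).
\end{equation}
\end{lemma}
The first bound in \eqref{eq:good} shows that
\begin{equation}\label{eq:sandwich}
A_{f-\varpi}(\delta)\cap\Gg(\delta)\subset\{\tau>\delta\},\qquad\{\tau>\delta\}\cap\Gg(\delta)\subset A_{f+\varpi}(\delta).
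\end{equation}
\begin{proof}
Let $I_k=[2^{-k-1},2^{-k}]$. For a continuous path $Y$, summing a geometric series gives $[Y]_{[0,2^{-n}]}\lesssim\sup_{k\ge n}[Y]_{I_k}$. Suppose that $[Z]_{I_k}\le1$ for all $k\ge n$. Then \eqref{eq:path} and Lemma \ref{lem:spaces}(2) give, for $s\le2^{-n}$, the second bound in \eqref{eq:good} as well as
\begin{equation}\label{eq:sigma}
|X_s-y(s)|\lesssim s^{H-\eta},\qquad|\sigma(X_s)-\sigma(y(0))|\le C_1s^{H/2}.
\end{equation}
With this constant $C_1$, define $Y_0=0$ and
\[
\D Y_s=b(X_s)\D s+\big(\sigma(X_s)-\sigma(y(0))\big)1_{\{|\sigma(X_s)-\sigma(y(0))|\le C_1s^{H/2}\}}\D W_s .
\]
Call $k$ \emph{bad} if $[Z]_{I_k}>1$ or $[Y]_{I_k}>2^{-3k\eta}$. By \eqref{eq:Kolm}, these two seminorms have conditional $L^q$ norms of order $2^{-k\eta}$ and $2^{-6k\eta}$. Hence, almost surely,
\begin{equation}\label{eq:badk}
\PP(k\text{ is bad}\,|\,\Ff_{2^{-k-1}})\lesssim_q2^{-kq}.
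\end{equation}
Let $\Gg(2^{-n})$ be the event that no $k\ge n$ is bad. On it, $Y_s=Z_s-\sigma(y(0))W_s$ and $[Y]_{[0,s]}\lesssim s^{3\eta}$ for $s\le2^{-n}$. By \eqref{eq:path},
\[
X_s-y(s)=\sigma(y(0))\int_0^sK(s-v)\D W_v+O(s^{H+2\eta}).
\]
Taylor's formula and \eqref{eq:sigma} give
\[
\sd(X_s)=\sd(y(s))+\nabla\sd(y(0))\cdot(X_s-y(s))+O(s^{H/2}s^{H-\eta}).
\]
So the error in \eqref{eq:good} is $O(s^{H+2\eta})$, which is at most $\varpi(s)/2$ if $t_*$ is small.

It remains to prove \eqref{eq:bad}, with $\delta=2^{-n}$. By \eqref{eq:badk}, almost surely only finitely many indices are bad. On the event in \eqref{eq:bad}, let $k\ge n$ be the largest one. Then $\Gg(2^{-k-1})$ holds, and so $A_{f+\varpi}(2^{-k-1})$ holds by \eqref{eq:sandwich}. This last event lies in $\Ff_{2^{-k-1}}$, and has probability $O(2^{kN}p(f))$ by Lemma \ref{lem:moving}(1)--(2). Multiply by \eqref{eq:badk} and sum over $k\ge n$.
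\end{proof}

\subsection{Proof of Theorem \ref{thm:BHP}}
Since the lateral data vanish, $u(0,y)=\EE[\varphi(T,X_T);\tau>T]$.

\smallskip
\noindent\underline{\textbf{Step 1:} Upper bound.}
By \eqref{eq:bad}, \eqref{eq:sandwich} and Lemma \ref{lem:moving},
\[
|u(0,y)|\le\PP(\tau>t_*)\lesssim\PP(A_{f+\varpi}(t_*))+p(f)\lesssim p(f).
\]

\noindent\underline{\textbf{Step 2:} A Gaussian constraint on $[0,\delta]$.}
Let $\delta\le\delta_0\le t_*$ be dyadic, and set $g=f-\varpi_\delta$, so that $A_g(\delta)=A_{f-\varpi}(\delta)$. By the Markov property,
\[
\EE[u(\delta,\lambda(\delta));A_g(\delta)]=\EE\big[\varphi(T,X_T);\ A_g(\delta),\ X\in D\text{ on }[\delta,T]\big].
\]
This differs from $u(0,y)$ by at most $\PP(A_g(\delta),\tau\le\delta)+\PP(\{\tau>\delta_0\}\setminus A_g(\delta))$. By \eqref{eq:bad} and \eqref{eq:sandwich}, the first probability is $O(\delta p(f))$. By the same two bounds at time $\delta_0$ and Lemma \ref{lem:moving}(4), the second is $O((\delta_0+\delta^{\eta/2}\delta_0^{-N})p(f))$. Take $\delta_0$ of order $\delta^{\eta/(4N)}$. For some $\kappa_0\in(0,\eta/2]$ and all small dyadic $\delta$, we obtain
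\begin{equation}\label{eq:step2}
u(0,y)=\EE[u(\delta,\lambda(\delta));A_g(\delta)]+O(\delta^{\kappa_0}p(f)).
\end{equation}

\noindent\underline{\textbf{Step 3:} A common payoff for two curves.}
Let $y,\tilde y\in\Yy_L$ and $\rho=|y-\tilde y|_\Hh$. By Step 1 we may assume that $\rho$ is small. Objects attached to $\tilde y$ carry a tilde. We have $\|f-\tilde f\|_\infty+|e-\tilde e|\lesssim\rho$. Choose an orthogonal matrix $O$ with $Oe=\tilde e$ and $|O-I|\lesssim\rho$, and drive $\tilde\lambda$ by $OW$. Then $\tilde B=B$ and $\tilde R=R$.

Let $r=\delta^M$, where the integer $M\ge2/\eta$ is fixed below, and assume that $\rho\le r$. Let $\hat\lambda$ be the lift started at time $r$ from the deterministic curve $S(r)y$ and driven by $W$. Then $\Xi:=u(\delta,\hat\lambda(\delta))$ depends only on the increments of $W$ after $r$, and $|\Xi|\le1$.

On $\tilde\Gg(r)$ we have $|\tilde\lambda(r)-S(r)y|_\Hh\lesssim r^{4\eta}$. Let $E=\{|\tilde\lambda(\delta)-\hat\lambda(\delta)|_\Hh>r^\eta\}$. By \eqref{eq:stab}, $\PP(E|\Ff_r)\lesssim_qr^q$ on $\tilde\Gg(r)$. Since $\PP(A_{\tilde g}(r))\lesssim r^{-N}p(\tilde f)$, this and \eqref{eq:bad} give
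\[
\PP\big(A_{\tilde g}(\delta)\cap(E\cup\tilde\Gg(\delta)^c)\big)\lesssim\delta\,p(\tilde f).
\]
On the rest of $A_{\tilde g}(\delta)$, \eqref{eq:good} gives $|\tilde\lambda(\delta)|_\Hh\lesssim1$ and $\sd(\tilde X_\delta)\gtrsim\varpi(\delta)\ge\delta$. As $r^\eta\le\delta^2$, for small $\delta$ the segment from $\tilde\lambda(\delta)$ to $\hat\lambda(\delta)$ lies in a set where $\Lambda(\delta,\cdot)\lesssim\delta^{-1}$. There Theorem \ref{thm:Dirichlet}(1) yields $|u(\delta,\tilde\lambda(\delta))-\Xi|\lesssim\delta^{-N}r^\eta$. Moreover $\PP(A_{\tilde g}(\delta))\lesssim\delta^{-N}p(\tilde f)$. The exponent $N$ does not depend on $M$, so we can fix $M$ with $\delta^{-2N}r^\eta\le\delta$. Then \eqref{eq:step2} becomes
\begin{equation}\label{eq:step3}
u(0,\tilde y)=\EE[\Xi;A_{\tilde g}(\delta)]+O(\delta^{\kappa_0}p(\tilde f)).
\end{equation}
The case $\tilde y=y$ gives the same formula for $y$, with the same $\Xi$.

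\smallskip
\noindent\underline{\textbf{Step 4:} H\"older continuity.}
Since $W-eB$ is independent of $B$,
\[
\EE[\Xi;A_g(\delta)]=\PP(A_g(r))\,\EE[\Xi\,\Pi_g(\delta)],\qquad p(g)=\PP(A_g(r))\,\EE\Pi_g(1).
\]
The small factor $\PP(A_g(r))$ cancels in the quotient. By Lemma \ref{lem:moving}(3), $p(g)=p(f)(1+O(\delta^{\eta/2}))$. With Step 1 and \eqref{eq:step3}, this gives
\[
\frac{u(0,y)}{\Psi(y)}=\frac{u(0,y)}{p(g)}+O(\delta^{\eta/2})=\frac{\EE[\Xi\,\Pi_g(\delta)]}{\EE\Pi_g(1)}+O(\delta^{\kappa_0}),
\]
and likewise for $\tilde y$. Since $\|g-\tilde g\|_\infty\lesssim\rho$, Lemma \ref{lem:memory} yields
\[
\Big|\frac{u(0,y)}{\Psi(y)}-\frac{u(0,\tilde y)}{\Psi(\tilde y)}\Big|\lesssim\delta^{\kappa_0}+\rho\,r^{-2N-1}.
\]
Choose the dyadic $\delta$ so that $r=\delta^M$ is of order $\rho^{1/(2N+2)}$. Then $\rho\le r$ for small $\rho$, and both terms are bounded by a positive power of $\rho$.

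\smallskip
\noindent\underline{\textbf{Step 5:} Lower bound.}
We have $\PP(A_{f-\varpi}(\delta))\ge p(f-\varpi)\gtrsim p(f)$, uniformly in $\delta$. By \eqref{eq:bad} we can fix $\delta$, independently of $y$, so that $\PP(A_{f-\varpi}(\delta)\cap\Gg(\delta))\gtrsim p(f)$. On this event $\tau>\delta$, $|\lambda(\delta)|_\Hh\lesssim1$, and $X_\delta$ lies in a fixed compact subset of $D$.

Since $D$ is connected, each point of that compact set can be joined in time $T-\delta$ to the centre of the ball in the statement. The paths can be chosen uniformly Lipschitz and uniformly away from $\partial D$. By Lemma \ref{lem:support}, $u(\delta,\lambda(\delta))$ is then bounded below on the event by a positive constant. As $u\ge0$ and $u(0,y)=\EE[u(\delta,\lambda(\delta));\tau>\delta]$, we get $u(0,y)\gtrsim p(f)$. The claim on $\tilde u/u$ follows by dividing $\tilde u/\Psi$ by $u/\Psi$.\qed

\appendix
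\section{Auxiliary results}

\subsection{Proof of Lemma \ref{lem:spaces}}\label{app:spaces}
(1) The weight $w_a$ is non-increasing in $a$, and $w_a(x-t)\le e^tw_a(x)$. Strong continuity follows by approximating $h$ and $h'$ in $L^2(w_a)$ by continuous functions with compact support in $(0,\infty)$. The last bound holds because $w_a(x)\gtrsim\rho^2e^{-x}$ for $x\ge\rho$.

(2) We have $|h(1)|\lesssim|h|_a$, and $|h(x)-h(x')|^2\lesssim|h|_a^2\int_x^{x'}v^{-1-2a}\D v$ for $x<x'$ in a bounded interval. Both claims follow.

(3) On $(0,2\rho)$ we have $w_{a'}\lesssim\rho^{2(a'-a)}w_a$. By (2), $|\chi_\rho'h|\lesssim\rho^{-1-a}|h|_a$ on $[\rho,2\rho]$. This gives the first bound, and in particular $|g|_a\lesssim|h|_a$. The second follows from the lower bound on $w_a$ in (1). By (1), $\Hh$ is dense in $E_a$. For $h\in\Hh$ we have $|\chi_\rho h|_a\lesssim\rho^{a/2}|h|_{a/2}\to0$, so $\Hh^0$ is dense as well.

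(4) For $j=1,2$ and $a<1/2-H$, scaling gives $\int_0^\infty(x+v)^{2H-1-2j}v^{1+2a}\D v=Cx^{2a+2H+1-2j}$. The terms of lower order obey the same bounds. Finally, $v^{2H-3}v^{1+2a_*}=v^{H-1}$ is integrable at $0$.\qed

\subsection{A uniform support estimate}
\begin{lemma}\label{lem:support}
For $M,\ep>0$ there is $c>0$ with the following property. If $|y|_\Hh\le M$, $\psi$ is $M$-Lipschitz and $|y(0)-\psi(0)|\le\ep/4$, then $\PP(\sup_{[0,T]}|X^y-\psi|\le\ep)\ge c$.
\end{lemma}
\begin{proof}
By \eqref{eq:path} there is $\ell>0$, independent of $M$, such that $\PP(\sup_{[0,\ell]}|X^z-z|\le\ep/4)\ge1/2$ for all $z\in\Hh$. Take $\rho<\ell/2$, depending on $M$ and $\ep$, such that $|y-\psi|\le\ep/2$ on $[0,2\rho]$. Let $z=\chi_\rho y+(1-\chi_\rho)\psi$. For the initial curve $z$, the event
\[
\big\{\sup\nolimits_{[0,\ell]}|X-\psi|\le\ep,\ |X_\ell-\psi(\ell)|\le\ep/4\big\}
\]
has probability at least $1/2$. Now $z-y\in\Hh^0$, and $\|(z-y)'\|$ is bounded in terms of $M$ and $\ep$. By \eqref{eq:Girs} and the Cauchy--Schwarz inequality, the same event has probability at least $c_1(M,\ep)>0$ for the initial curve $y$. By \eqref{eq:path} there is $M_1\ge M$ such that $\PP(|\lambda^y(\ell)|_\Hh>M_1)\le c_1/2$. Apply the Markov property at time $\ell$, replace $M$ by $M_1$, and repeat $\lceil T/\ell\rceil$ times.
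\end{proof}

\begin{thebibliography}{BMS13}
\bibitem[AD13]{AD13} F. Aurzada and S. Dereich. Universality of the asymptotics of the one-sided exit problem for integrated processes. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 49 (2013).
\bibitem[AK20]{AK20} F. Aurzada and M. Kilian. Asymptotics of the persistence exponent of integrated fractional Brownian motion and fractionally integrated Brownian motion. arXiv:2007.01254.
\bibitem[BD18]{BD18} C.-E. Br\'ehier and A. Debussche. Kolmogorov equations and weak order analysis for SPDEs with nonlinear diffusion coefficient. \emph{J. Math. Pures Appl.} 119 (2018).
\bibitem[Ber96]{Ber96} J. Bertoin. \emph{L\'evy Processes}. Cambridge University Press, 1996.
\bibitem[BMS13]{BMS13} A. J. Bray, S. N. Majumdar and G. Schehr. Persistence and first-passage properties in non-equilibrium systems. \emph{Adv. Phys.} 62 (2013).
\bibitem[Bor74]{Bor74} C. Borell. Convex measures on locally convex spaces. \emph{Ark. Mat.} 12 (1974).
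\bibitem[DL10]{DL10} G. Da Prato and A. Lunardi. On the Dirichlet semigroup for Ornstein--Uhlenbeck operators in subsets of Hilbert spaces. arXiv:1006.1523.
\bibitem[Eis03]{Eis03} N. Eisenbaum. On the infinite divisibility of squared Gaussian processes. \emph{Probab. Theory Related Fields} 125 (2003).
\bibitem[FP10]{FP10} N. Fournier and J. Printems. Absolute continuity for some one-dimensional processes. \emph{Bernoulli} 16 (2010).
\bibitem[FSY99]{FSY99} E. B. Fabes, M. V. Safonov and Y. Yuan. Behavior near the boundary of positive solutions of second order parabolic equations. II. \emph{Trans. Amer. Math. Soc.} 351 (1999).
\bibitem[GP25]{GP25} I. Gasteratos and A. Pannier. Kolmogorov equations for stochastic Volterra processes with singular kernels. arXiv preprint, September 2025.
\bibitem[KR80]{KR80} S. Karlin and Y. Rinott. Classes of orderings of measures and related correlation inequalities. I. \emph{J. Multivariate Anal.} 10 (1980).
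\bibitem[Kry83]{Kry83} N. V. Krylov. Boundedly inhomogeneous elliptic and parabolic equations in a domain. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 47 (1983).
\bibitem[Mol99]{Mol99} G. M. Molchan. Maximum of a fractional Brownian motion: probabilities of small values. \emph{Comm. Math. Phys.} 205 (1999).
\bibitem[M\"on26]{Mon26} C. M\"onch. Local structure at the maximum and sharp persistence asymptotics of rough fractional Brownian motion. arXiv:2607.21374.
\bibitem[Pan26]{Pan26} A. Pannier. Functional integration by parts formulae for stochastic Volterra processes. arXiv:2605.30068.
\bibitem[Ray58]{Ray58} D. Ray. Stable processes with an absorbing barrier. \emph{Trans. Amer. Math. Soc.} 89 (1958).
\bibitem[SP26]{SP26} \emph{Sharp persistence asymptotics for fractional Brownian motion}. arXiv:2612.33510.
\bibitem[Uch80]{Uch80} K. Uchiyama. Brownian first exit from and sojourn over one sided moving boundary and application. \emph{Z. Wahrsch. Verw. Gebiete} 54 (1980).
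\bibitem[VZ19]{VZ19} F. Viens and J. Zhang. A martingale approach for fractional Brownian motions and related path dependent PDEs. \emph{Ann. Appl. Probab.} 29 (2019).
\end{thebibliography}

\end{document}
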